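\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Infinitely many positively curved Finsler manifolds\\ in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct Finsler metrics of positive flag curvature by deforming singular limits of normal homogeneous Finsler metrics. The deformation is a Hilbert transform along the geodesic flow, and it reduces positivity to a linear condition on the short closed geodesics. The main result is that in every even dimension at least six there are infinitely many homotopy types of closed simply connected manifolds with a smooth Finsler metric of positive flag curvature. We also prove that every product of simply connected spheres with at most one odd dimensional factor carries such a metric, whatever the number of factors.
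\end{abstract}

\section{Introduction}

The aim of this paper is to find new closed manifolds with positive flag curvature. In Riemannian geometry the first examples beyond the rank one symmetric spaces were Berger's normal homogeneous spaces \cite{Ber}. Aloff and Wallach \cite{AW} later found infinitely many homotopy types in dimension seven. Even dimensions have behaved differently. Wallach's list \cite{Wal} of homogeneous examples is finite in each even dimension, and to our knowledge no infinite family of positively curved manifolds of one even dimension has been found; see \cite{Zi} for a survey.

Xu and Deng \cite{XD} defined normal homogeneous Finsler spaces and showed that they have non-negative flag curvature. They also showed that flat totally geodesic tori prevent positive curvature, except on the spaces of the Riemannian list. With Huang and Hu \cite{XDHH} they proved that in even dimensions arbitrary invariant Finsler metrics give no spaces beyond Wallach's. Odd dimensions are studied in \cite{XZ}; see also the survey \cite{DX}. These classifications are steps towards the question of which closed manifolds carry positively curved Finsler metrics. We show that without homogeneity the finiteness in even dimensions disappears.

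\begin{theorem}\label{main1}
In every even dimension at least $6$ there are infinitely many homotopy types of closed simply connected manifolds which admit smooth Finsler metrics of positive flag curvature.
\end{theorem}

The examples are explicit. For integers $m,k\ge1$ let the circle act on $S^{2m+1}\times S^2\subset\mathbb{C}^{m+1}\times\mathbb{C}\times\mathbb{R}$ by $\lambda(z,\zeta,h)=(\lambda z,\lambda^k\zeta,h)$, and denote the quotient by $M_{m,k}$. It is the $\CP^1$-bundle $\mathbb{P}(\mathcal{O}\oplus\mathcal{O}(k))$ over $\CP^m$. For example, $M_{1,1}=\CP^2\#\overline{\CP^2}$.

\begin{theorem}\label{main2}
Every $M_{m,k}$ admits a smooth Finsler metric of positive flag curvature.
\end{theorem}

The method also applies to symmetric spaces of arbitrarily high rank, such as $S^2\times\cdots\times S^2$.

\begin{theorem}\label{main3}
Let $M$ be a product of any number of spheres of dimension at least $2$, at most one of which is odd dimensional. Then $M$ admits a smooth Finsler metric of positive flag curvature.
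\end{theorem}

In both theorems the metric can be taken $(1+\varepsilon)$-bi-Lipschitz to the standard non-negatively curved Riemannian metric, for any $\varepsilon>0$. Our metrics are not reversible. We do not treat products with two or more odd dimensional factors.

We now describe the method and its sources. Flag curvature is the Schwarzian derivative of a curve of Lagrangian subspaces \cite{AZ,AD2}. If this curve extends to a Pick function on the upper half plane, the curvature is non-negative. Lempert and Sz\H{o}ke \cite{LS} used this mechanism for entire Grauert tubes. We deform the metric so that the Pick property survives up to an error of third order, while positive curvature is gained at second order. The deformation is the formal solution of a Riemann--Hilbert problem, in the spirit of Lempert's stationary discs \cite{Lem}.

Such a solution is normally singular where a frequency of the geodesic flow changes sign. We avoid this by starting from a degenerate normal homogeneous metric, for which each relevant frequency vanishes on an open set before changing sign. A Killing field is added, as in Katok's examples \cite{Kat}, to remove most closed geodesics.

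Section 2 contains preliminaries. In Section 3 we construct the deformation and prove a linear criterion for positive curvature. In Section 4 we show that the criterion only needs to be checked on short closed geodesics. Sections 5 and 6 contain the proofs of Theorems \ref{main1}--\ref{main3}.

\section{Preliminaries}

\subsection{Jacobi curves and flag curvature}

Let $H$ be a smooth positive function on $T^*M\backslash0$, homogeneous of degree one, with Hamiltonian flow $\phi_t$. It is the dual norm of a Finsler metric if and only if its fibre Hessian is positive definite modulo the radial direction. In that case $\phi_t$ is the geodesic flow on $\{H=1\}$.

Let $V$ be the vertical distribution. The \emph{Jacobi curve} at a point $\xi=(x,p)$ with $H(\xi)=1$ is the curve of Lagrangian subspaces
$$\Lambda(t)=d\phi_{-t}(V_{\phi_t\xi})\subset T_\xi T^*M .$$
Each of them contains the radial vector. Choose linear symplectic coordinates $(X,P)$ on $T_\xi T^*M$ such that the radial vector is $(0,p)$ and $\Lambda(t)=\{X=-S(t)P\}$ for small $t$. Then $S(t)$ is symmetric and $S(t)p=0$. Put
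\begin{equation}\label{Q}
Q_S(q,q')=\langle S'(0)q',q'\rangle-\langle S''(0)q,q'\rangle+\tfrac16\langle S'''(0)q,q\rangle .
\end{equation}

\begin{lemma}\label{jacobi}
If at every $\xi$ the form $Q_S$ is positive definite for $q,q'$ in a complement of $p$, then $H$ is dual to a Finsler metric of positive flag curvature.
\end{lemma}

\begin{proof}
Work modulo $p$. The hypothesis says that $S'$ and the Schur complement $\frac16S'''-\frac14S''(S')^{-1}S''$ are positive definite at $0$. By the transformation law of the matrix Schwarzian derivative \cite{AZ,AD2}, this does not depend on the coordinates. In canonical coordinates $S'(0)$ is the fibre Hessian of $H$, so $H$ is dual to a Finsler metric. In the coordinates given by a parallel orthonormal frame along the geodesic, the Jacobi equation gives $S(t)=tI+\frac13t^3R+O(t^4)$, where $R$ is the Riemann curvature. Hence $R>0$.
\end{proof}

\subsection{Submersions}\label{sub}

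Let a compact group $U$ act freely on $N$ and put $M=N/U$. A covector is \emph{horizontal} if it annihilates the $U$-orbit. A $U$-invariant function $H$ on $T^*N\backslash0$, restricted to horizontal covectors, defines a function on $T^*M\backslash0$; compare \cite{AD1}. The Jacobi curves of the latter are the symplectic reductions of those of $H$ by the tangent space of the $U$-orbit in $T^*N$.

We use local coordinates on $N$ in which $U$ acts by translations; for us $U$ is trivial or a circle. In the associated coordinates $(X,P)$ this tangent space lies in $\{P=0\}$, and the reduction replaces $S(t)$ by its restriction to horizontal covectors. So to apply Lemma \ref{jacobi} on $M$, it suffices to test $Q_S$ on horizontal $q,q'$.

\subsection{Pick functions}

A \emph{Pick function} is a holomorphic function $S$ on the upper half plane whose values are symmetric matrices with $\im S\ge0$. It has a representation
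\begin{equation}\label{herglotz}
S(z)=A+az+\int\Big(\frac1{t-z}-\frac t{1+t^2}\Big)d\rho(t),
\end{equation}
with $A$ real, $a\ge0$ and $\rho$ a non-negative matrix measure \cite{GT}. On an interval where $S$ extends smoothly, $d\rho=\pi^{-1}\im S\,dt$.

\begin{lemma}\label{pick}
Fix an interval $I$ around $0$ and a closed disc $D$ in the upper half plane. Let $S$ be a Pick function which extends smoothly to $I$, with $\|\im S\|_{C^5(I)}\le\eta\le1$ and $\|S\|\le C_0$ on $D$. Suppose that $|q|^2+|q'|^2=1$ and $Q_{\re S}(q,q')\le\eta$. Then there are real vectors $b_0,b_1$ such that
$$|S(z)(q-zq')-b_0-zb_1|\le C\sqrt\eta\qquad\mbox{for }z\in D,$$
where $C$ depends only on $I$, $D$, $C_0$ and the size of the matrices.
\end{lemma}

\begin{proof}
Remove the part of $\rho$ near $0$ with a smooth cutoff. This changes $S$ on $D$, and its $3$-jet at $0$, by $O(\eta)$. So we may assume that $\rho$ vanishes near $0$ and $Q_S(q,q')\le C\eta$. Then (\ref{herglotz}) gives
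$$Q_S(q,q')=\langle aq',q'\rangle+\int t^{-4}\langle d\rho\,(q-tq'),q-tq'\rangle,$$
$$\frac{(S(z)-S(0))(q-zq')-zS'(0)q}{z^2}=-aq'+\int\frac{d\rho\,(q-tq')}{t^2(t-z)} .$$
Also $a+\int|t-z|^{-2}d\rho=\im S(z)/\im z$. By the Cauchy--Schwarz inequality, the last displayed vector has squared norm at most $Q_S(q,q')\|\im S(z)\|/\im z$.
\end{proof}

\subsection{Products of spheres}

From now on $N=S_1\times\cdots\times S_n$ is a product of unit spheres of dimension at least $2$. We identify vectors and covectors. Each $S_j$ lies in some $\mathbb{C}^l$ or $\mathbb{C}^l\times\mathbb{R}$, and $T$ is the torus which rotates all the complex coordinates. The subgroup $U\subset T$ is trivial or a circle acting freely, and $M=N/U$. We fix a Killing field $W\in\mathrm{Lie}(T)$ with $|W|\le1/2$.

For $\xi=(x,p)$ put $r_j=|p_j|$, $r=(r_1,\dots,r_n)$ and $\mu=\langle p,W\rangle$. Where $r_j\neq0$, the function $r_j$ generates a circle action, the unit speed geodesic flow of $S_j$. For $J\subset\{1,\dots,n\}$ we get an action of $T_J=T\times(S^1)^J$ on the set $\{r_j\ne0,\ j\in J\}$. A function $F$ on this set has Fourier components $F_k$, with
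$$F_k(\theta\xi)=e^{i\langle k,\theta\rangle}F_k(\xi),\qquad k=(k_0,k')\in\widehat T\times\mathbb{Z}^J\subset\widehat T\times\mathbb{Z}^n.$$
We call $k$ a \emph{mode} of $F$ if $F_k\not\equiv0$. For $y\in\mathbb{R}^n$, the \emph{frequency} of $k$ is the affine function
$$\nu_k(y)=\langle k_0,W\rangle+\langle k',y\rangle.$$

\section{Deformations of normal homogeneous Finsler metrics}

\subsection{Active vector fields}

Let $\xi=(x,p)\neq0$ be horizontal. Let $y=(y_1,\dots,y_n)$ satisfy $y_j\ge0$, with $y_j=0$ if $r_j=0$. Let $\theta(t)=t(W,y)$ be the corresponding one-parameter group, and let $\gamma(t)$ be the base point of $\theta(t)\xi$. Thus we follow a great circle with speed $y_j$ in each factor and then apply $\exp(tW)$. For $v\in T_xN$, we define $v(t)\in T_{\gamma(t)}N$ by parallel transport along the great circles, followed by $\exp(tW)$.

A covector $q$ at $x$ is \emph{flat} if it is horizontal, is not a multiple of $p$, and $q_j$ is a multiple of $p_j$ whenever $y_j>0$.

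\begin{definition}
Let $Y$ be a $U$-invariant vector field on $N$ and let $q$ be flat. For $j$ with $y_j>0$ and a unit vector $e\in T_{x_j}S_j$ orthogonal to $p_j$, put
\begin{equation}\label{signal}
\sigma(t)=\langle\tilde q(t),\nabla_{e(t)}Y\rangle,\qquad \tilde q=q-\frac{\langle q,p_j\rangle}{r_j^2}\,p .
\end{equation}
We say that $Y$ is \emph{active} at $(\xi,y,q)$ if $\int\sigma\vartheta\,dt\ne0$ for some $j$, some $e$, and some Schwartz function $\vartheta$ whose Fourier transform has compact support in $(-y_j,y_j)$.
\end{definition}

Note that $\tilde q$ has no component in $S_j$. If $Y$ is polynomial, then $\sigma$ is a trigonometric polynomial, and activity means that some $\sigma$ has a frequency in $(-y_j,y_j)$.

The basic case is $|p|=1$ and $y=r$. Then $\theta(t)\xi$ is an orbit of the Hamiltonian $|p|+\mu$, which defines a Randers metric $F_W$ on $M$. Let $\mathcal{X}$ be the compact set of pairs $(\xi,q)$ with $\xi$ horizontal, $|p|=|q|=1$, $q\perp p$, and $q$ flat for $y=r$. Activity is an open condition on $\mathcal{X}$, and also on $Y$ in the $C^1$ topology.

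The following theorem is our main tool.

\begin{theorem}\label{criterion}
Suppose that a $U$-invariant polynomial vector field $Y$ is active at every point of $\mathcal{X}$. Then $M$ admits smooth Finsler metrics of positive flag curvature which are arbitrarily close to $F_W$ in the uniform topology.
\end{theorem}

The rest of this section is the proof. Put $g=\langle p,Y\rangle$. Since $Y$ is polynomial, the modes of $g$, for all $J$, lie in a finite set. Fix a finite set $\mathcal{K}\subset\widehat T\times\mathbb{Z}^n$ which contains these modes, their pairwise sums, and the elements $(0,k')$ with $k'$ a standard basis vector. We take $\mathcal{K}$ invariant under $k\mapsto-k$ and under sign changes of the entries of $k'$.

\subsection{A degenerate normal homogeneous metric}

\begin{lemma}\label{norm}
There is a smooth convex function $\Phi$ on $\mathbb{R}^n$, even in each variable and arbitrarily $C^1$-close to $|r|$ on the annulus $\frac14\le|r|\le4$, with the following properties on this annulus. Write $y=\nabla\Phi(r)$.
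\begin{description}
\item{\rm (1)} For each $k\in\mathcal{K}$, every point has a neighborhood on which $\nu_k(y)\ge0$, or one on which $\nu_k(y)\le0$.
\item{\rm (2)} $y_j$ vanishes identically near $\{r_j=0\}$.
\item{\rm (3)} $Y$ is active at $(\xi,y,q)$ for every horizontal $\xi$ and every flat $q$.
\end{description}
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be a polyhedral norm, close to the Euclidean norm and even in each variable. For small $\eta>0$ consider the polytope
$$\Pi=\Big\{y\ \Big|\ \|y\|+\eta\sum_{k\in\mathcal{K}}|\nu_k(y)|\le1\Big\}.$$
On a proper face of $\Pi$ this sum of convex functions is constant, so each summand is affine. Hence no $\nu_k$ takes both signs on a proper face.

Let $\Phi$ be the convolution of the support function of $\Pi$ with a radial mollifier of small support. Near any nonzero point, the gradients of the support function lie in a single proper face. By compactness the same holds for $\nabla\Phi$ near each point of the annulus, once the support of the mollifier is small enough. This gives (1). Since $y_j$ is odd in $r_j$, (1) implies (2).

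As $\Pi$ tends to the unit ball and the mollifier shrinks, $\Phi\to|r|$ in $C^1$ on the annulus. Suppose that (3) fails along such a sequence. Normalize the offending pairs by $|p|=|q|=1$ and $q\perp p$, and pass to a limit. The limit lies in $\mathcal{X}$. The curves $\gamma$ and the transported vectors converge locally uniformly. So a nonzero integral $\int\sigma\vartheta$ for the limit gives nonzero integrals along the sequence, which is a contradiction.
\end{proof}

Let $\Sigma=\{\Phi(r)+\mu=1\}\subset T^*N$. By (2) it is a smooth hypersurface, and it is star-shaped in each fibre. Let $H$ be the function, homogeneous of degree one, with $H=1$ on $\Sigma$. Then $H=\Psi(r,\mu)$, where $\Psi$ is the gauge of the convex set $\{\Phi(r)+\mu\le1\}\subset\mathbb{R}^{n+1}$. In particular $\Psi$ is convex. The function $H$ may have a degenerate fibre Hessian. We regard $y=\nabla\Phi(r)$ and $\nu_k=\nu_k(y)$ as functions on $\Sigma$, extended homogeneously with degree zero. Note that $y_j\ge0$.

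Call $J$ \emph{admissible} on an open set if $r_j\neq0$ there for $j\in J$, and $y_j\equiv0$ there for $j\notin J$. By (2), every point has an invariant conic neighborhood with an admissible $J$. On it the flow of $H$ is
\begin{equation}\label{flow}
\phi_t(\xi)=\theta(ct)\xi,\qquad d\phi_t=d\theta(ct)\circ(1+tB).
\end{equation}
Here $c>0$ is constant along each orbit. The map $B$ is the linear Hamiltonian vector field of the quadratic form $\frac12\sum\Psi_{ab}\,dI_a\,dI_b$, where the $I_a$ are the commuting functions $\mu$ and $r_j$, $j\in J$. This form is non-negative and $B^2=0$. Moreover $B$ kills the radial vector, and its image is tangent to the level sets of the momentum of $U$.

\subsection{The Hilbert transform and the deformation}

\begin{lemma}\label{hilbert}
Let $F$ be a real, smooth, $U$-invariant function on $T^*N\backslash0$, homogeneous of degree one, whose modes lie in $\mathcal{K}$. There is a function $\mathsf{H}F$ with the same properties, whose modes are among those of $F$, such that for every admissible $J$
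$$(\mathsf{H}F)_k=i\,\mathrm{sign}(\nu_k)F_k\qquad\mbox{wherever }\nu_k\ne0 .$$
\end{lemma}

\begin{proof}
Cover $\Sigma$ by finitely many open sets $O_a$, defined by conditions on $r$, such that some $J_a$ is admissible on $O_a$ and no $\nu_k$, $k\in\mathcal{K}$, takes both signs on $O_a$. Let $\epsilon_k^a$ be the sign which $\nu_k$ takes on $O_a$, or $0$ if $\nu_k$ vanishes identically there. Take a subordinate partition of unity $\chi_a$, depending smoothly on $r_1^2,\dots,r_n^2$ and extended homogeneously. Put
$$\mathsf{H}F=\sum_a\chi_a\sum_k i\epsilon^a_kF_k,$$
where the inner sum uses $T_{J_a}$. This is real because $\epsilon^a_{-k}=-\epsilon^a_k$. Two admissible sets can be compared through their union. The additional indices have $y_j\equiv0$ and do not affect the frequencies. The assertion follows.
\end{proof}

Call a complex function $F$ a \emph{Hardy function} if $F_k=0$ on the open set $\{\nu_k<0\}$, for all $k$. Lemma \ref{hilbert} shows that $\mathsf{H}F+iF$ is a Hardy function.

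Fix $b\in\{\frac12,-\frac12\}$, with the sign specified below, and define
$$f_1=\mathsf{H}g,\qquad f_2=b\,\mathsf{H}\{f_1,g\}.$$
Let $\psi_s$ be the time one flow of the Hamiltonian $sf_1+s^2f_2$. It is a homogeneous $U$-equivariant symplectomorphism, so it preserves the horizontal covectors. We shall prove that for small $s>0$ the function $H\circ\psi_s$ defines a positively curved Finsler metric on $M$. The map $d\psi_s$ carries the Jacobi curves of $H\circ\psi_s$ to the curves
$$\Lambda_s(t)=d\phi_{-t}\big((\psi_{s*}V)_{\phi_t\xi}\big),\qquad\xi\in\Sigma .$$
We write them as $\{X=-S(t)P\}$ in the coordinates of Section \ref{sub}.

\subsection{The Pick property}

We work on a small invariant neighborhood of a point of $\Sigma$, with an admissible $J$. All estimates are uniform on it.

Let $(X,P)$ now denote the components of a tangent vector to $T^*N$ in the Levi-Civita splitting. Put
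$$\zeta_\pm=\kappa^{-1/2}P\pm i\kappa^{1/2}X,$$
where $\kappa=r_j$ on the factors $j\in J$ and $\kappa=1$ on the others. Every real Lagrangian subspace is a graph $\zeta_-=Z\zeta_+$ with $Z$ symmetric and unitary. The Hermitian form $|\zeta_+|^2-|\zeta_-|^2$ is invariant under real symplectic maps. Hence the condition $\|Z\|<1$ on a complex Lagrangian subspace is equivalent to $\im S>0$, in any real symplectic coordinates.

For $\theta\in T_J$ let $Z(\theta)$ be the matrix of the distribution $\theta^*(\psi_{s*}V)$, and expand
$$Z(\theta)=Z_0(\theta)+sZ_1(\theta)+s^2Z_2(\theta)+O(s^3).$$
The Jacobi equation on a sphere shows that
\begin{equation}\label{Z0}
Z_0(\theta)=e^{2i\theta_j}\ \mbox{ on }p_j^\perp\subset TS_j\ \ (j\in J),
\end{equation}
and that $Z_0(\theta)$ is the identity on the orthogonal complement of these subspaces.

\begin{lemma}\label{hardy}
For a suitable sign of $b$, the matrices $Z_0,Z_1,Z_2$ at any point $\xi$ are trigonometric polynomials in $\theta$, all of whose modes satisfy $\nu_k(\xi)\ge0$.
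\end{lemma}

\begin{proof}
A Hamiltonian $F$ acts infinitesimally on Lagrangian distributions. In terms of $Z$, this action is
$$\mathcal{L}_F(Z)=-X_F\cdot Z+(\mbox{a quadratic polynomial in }Z),$$
where $X_F$ is the Hamiltonian vector field and the coefficients of the polynomial are linear in the $2$-jet of $F$. The formula extends complex linearly in $F$. So complex Hamiltonians act on formal power series in $s$, and the Campbell--Hausdorff formula applies. Modulo $s^3$ it gives
$$\exp(\mathcal{L}_{sF_1+s^2F_2})\exp(\mathcal{L}_{-isg})=\exp\big(\mathcal{L}_{s(F_1-ig)+s^2(F_2-ib\{F_1,g\})}\big),$$
where $b=\pm\frac12$ is determined by the sign convention for the Poisson bracket. This is our choice of $b$. Take the Hardy functions
$$F_1=f_1+ig,\qquad F_2=f_2+ib\{f_1,g\}.$$
The right hand side is then the action of $\psi_s$. Since $g$ is linear in $p$, its flow preserves $V$. Therefore $\psi_{s*}V=\exp(\mathcal{L}_{sF_1+s^2F_2})V$ modulo $s^3$.

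Pulling back by $\theta$ replaces $V$ by $\theta^*V$ and $F_i$ by $F_i\circ\theta$. Thus $Z_1(\theta)$ and $Z_2(\theta)$ are polynomials in the jets at $\xi$ of $Z_0(\theta)$, $F_1\circ\theta$ and $F_2\circ\theta$, with coefficients independent of $\theta$. By (\ref{Z0}) and the Hardy property, these jets only have modes with $\nu_k(\xi)\ge0$.
\end{proof}

For complex $z$ put $Z_i[z]=Z_i(\theta(cz))$. By Lemma \ref{hardy} these are entire functions, bounded on the upper half plane. Since $Z(\theta)$ is unitary, there is a constant $C$ such that
$$\widehat Z[z]=(1-Cs^3)\big(Z_0[z]+sZ_1[z]+s^2Z_2[z]\big)$$
has norm less than $1$ on the real axis, uniformly in $z$. By the maximum principle the same holds on the upper half plane.

Let $\widehat\Lambda(z)$ be the image of the graph of $\widehat Z[z]$ under $1-zB$. In suitable real symplectic coordinates $B(X,P)=(hP,0)$ with $h\ge0$, and then $1-zB$ adds $zh$ to the matrix $S$. So $\widehat\Lambda(z)$ is represented by a Pick function. In the coordinates of Section \ref{sub} we denote this function by $\widehat S$. It is holomorphic and bounded on a fixed disc around $0$. By (\ref{flow}),
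\begin{equation}\label{close}
\widehat S-S=O(s^3)\quad\mbox{in }C^5\mbox{ on a fixed real interval around }0 .
\end{equation}

\subsection{The first order term}

\begin{lemma}\label{window}
Let $\xi\in\Sigma$ be horizontal, let $q$ be flat, and let $j$ and $e$ be as in (\ref{signal}). Let $\beta(t)$ be the fibre Hessian of $f_1$ at $\theta(t)\xi$, evaluated on $q(t)$ and $e(t)$. Then $\beta$ and $\sigma/r_j$ have the same Fourier coefficients at all frequencies in $(-y_j,y_j)$.
\end{lemma}

\begin{proof}
Put $\xi_a=(x,p+aq)$, and keep $y=y(\xi)$ fixed in the definition of $\theta(t)$. Since $q$ is flat, $\theta(t)\xi_a=(\gamma(t),p(t)+aq(t))$. At this point consider the complex tangent vectors
$$\eta_\pm(t,a):\quad (X,P)=\big(\pm i\,e(t)/r_j(\xi_a),\ e(t)\big).$$
The Jacobi equation gives $d\theta(t)\,\eta_\pm(0,a)=e^{\mp iy_jt}\eta_\pm(t,a)$. For a function $F$ put
$$\beta_\pm^F(t)=\partial_a\,dF(\eta_\pm(t,a))\big|_{a=0}.$$
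It follows that the coefficient of $\beta^F_\pm$ at a frequency $\omega$ comes from the modes of $F$ with $\nu_k(\xi)=\omega\mp y_j$.

If $|\omega|<y_j$, these frequencies are negative for $\beta_+$ and positive for $\beta_-$. By Lemma \ref{hilbert}, the coefficient of $\beta=\frac12(\beta_+^{f_1}+\beta_-^{f_1})$ at $\omega$ equals that of $-\frac i2(\beta^g_+-\beta^g_-)$. Since $dg(X,P)=\langle P,Y\rangle+\langle p,\nabla_XY\rangle$, the latter function is
$$\partial_a\frac{\langle p(t)+aq(t),\nabla_{e(t)}Y\rangle}{r_j(\xi_a)}\Big|_{a=0}=\frac{\sigma(t)}{r_j}.$$
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}

Assume to the contrary that $H\circ\psi_s$ does not define a positively curved Finsler metric on $M$, for a sequence $s\to0$. By Lemma \ref{jacobi} there are horizontal points $\xi_s\in\Sigma$ and horizontal covectors $q_s,q_s'$, orthogonal to $p_s$, with
$$|q_s|^2+|q_s'|^2=1,\qquad Q_S(q_s,q_s')\le0 .$$
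Pass to a subsequence such that $\xi_s\to\xi$, and work near $\xi$.

By (\ref{close}), Lemma \ref{pick} applies to $\widehat S$ with $\eta=O(s^3)$, on a small closed disc $D$ in the upper half plane. It gives an affine function $v_s(z)\in T_{\xi_s}T^*N\otimes\mathbb{C}$, with bounded real coefficients and $P$-component $q_s-zq_s'$, whose distance from $\widehat\Lambda(z)$ is $O(s^{3/2})$ on $D$. Put $w_s(z)=(1+zB)v_s(z)$. This is a polynomial of degree at most two, and
\begin{equation}\label{key}
\zeta_-(w_s(z))-\big(Z_0[z]+sZ_1[z]\big)\zeta_+(w_s(z))=O(s^{3/2})\qquad\mbox{on }D .
\end{equation}
After passing to a further subsequence, $v_s\to v$ and $w_s\to w$.

\medskip\noindent\textbf{The terms of order zero.}\quad In the limit, $\zeta_-(w)=Z_0[z]\zeta_+(w)$. If $y_j(\xi)>0$, then $e^{2icy_jz}$ is not a rational function, so the components of $\zeta_\pm(w)$ in $p_j^\perp\subset TS_j$ vanish. On all other components $Z_0[z]$ is the identity. Hence $w(z)$ is vertical:
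$$w(z)=q^{(0)}+zq^{(1)}+z^2q^{(2)},$$
where $q^{(l)}_j$ is a multiple of $p_j$ whenever $y_j>0$.

Both $v$ and the image of $B$ are tangent to the zero level of the momentum of $U$, so each $q^{(l)}$ is horizontal. If all $q^{(l)}$ were multiples of $p$, then $v=(1-zB)w=w$, because $B$ kills the radial vector. This is impossible, since the $P$-component of $v$ is nonzero and orthogonal to $p$. So some $q^{(l)}$ is flat.

\medskip\noindent\textbf{The terms of order one.}\quad Fix $j$ with $y_j(\xi)>0$ and a unit vector $e\perp p_j$ in $TS_j$, and extend $e$ smoothly to nearby points. Take the $e$-component of (\ref{key}) and apply the operator
$$\mathcal{D}_s=\partial_z^3\,(\partial_z-2icy_j)^3,$$
with $c$ and $y_j$ evaluated at $\xi_s$. By (\ref{Z0}) it kills the terms which do not involve $Z_1$. Divide by $s$ and use Cauchy's estimates. In the limit we obtain
\begin{equation}\label{limit}
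\mathcal{D}_0\big\langle e,Z_1[z]\zeta_+(w(z))\big\rangle=0 .
\end{equation}

The first variation of $\psi_{s*}V$, regarded as a quadratic form on $V$, is the fibre Hessian of $f_1$ up to sign. Under pullback by $\theta(t)$, the vertical vector $q^{(l)}(t)$ becomes $q^{(l)}$. The vertical vector $e(t)$ becomes a vector whose $\zeta_+$-component is a constant multiple of $e^{-iy_jt}e$. Consequently
$$\langle e,Z_1(\theta(t))\zeta_+(q^{(l)})\rangle=C_j\,e^{iy_jt}\beta_l(t),\qquad C_j\neq0,$$
where $\beta_l$ is the function $\beta$ of Lemma \ref{window} for $q^{(l)}$.

The functions $z^le^{i\omega z}$ are linearly independent. So (\ref{limit}) shows that each $\beta_l$ has no frequencies other than $\pm y_j$. This holds for all $j$ and $e$. By Lemma \ref{window}, $Y$ is not active at the flat covector found above. This contradicts (3) of Lemma \ref{norm}.

Finally, $H\circ\psi_s$ is uniformly close to $|p|+\mu$ when $\Phi$ is close to $|r|$ and $s$ is small. This completes the proof of Theorem \ref{criterion}.

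\section{Reduction to short closed geodesics}

We show that a generic vector field is active along every geodesic which does not close up soon.

\begin{proposition}\label{short}
There is a number $\tau_0$, depending only on $N$ and $U$, with the following property for every $W$ with $|W|\le1/2$. Suppose that a $U$-invariant polynomial field $Y_0$ is active at all $(\xi,q)\in\mathcal{X}$ for which $\xi$ defines a closed geodesic of $F_W$ of length at most $\tau_0$. Then some $U$-invariant polynomial field is active on all of $\mathcal{X}$.
\end{proposition}

\begin{proof}
Fix an integer $d>3\dim N$. Fix a real Schwartz function $\vartheta$ with $\vartheta(0)=1$, whose Fourier transform has compact support in $(-n^{-1/2},n^{-1/2})$. Let $(\xi,q)\in\mathcal{X}$, and suppose that its geodesic $\bar\gamma$ in $M$ has no period at most $\tau_0$. Choose $j$ with $r_j\ge n^{-1/2}$, and choose $e$ as in (\ref{signal}). We claim that for suitable $t_1,\dots,t_d$ the linear functionals
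\begin{equation}\label{func}
Y\mapsto\int\sigma(t)\vartheta(t-t_i)\,dt,\qquad 1\le i\le d,
\end{equation}
are linearly independent on the smooth $U$-invariant fields. The constants below depend only on $N$, $U$ and $\vartheta$.

\medskip\noindent\textbf{Choice of the times.}\quad The inner product of $e(t)$ with the Killing field of $U$ is a linear combination of $\cos r_jt$ and $\sin r_jt$. So every interval of length $\pi\sqrt n$ contains a subinterval on which the projection $\bar e(t)\in TM$ of $e(t)$ has length at least $1/2$. We take $t_i$ in such a subinterval of $[iL,iL+\pi\sqrt n]$. Here $L$ is so large that $|\vartheta(t_l-t_i)|<1/(4d)$ for $l\ne i$. We take $\tau_0>4(dL+\pi\sqrt n)$.

The curve $\bar\gamma$ is real analytic and immersed. It has only finitely many double points on $[-\tau_0/2,\tau_0/2]$. Indeed, otherwise in Riemannian arc length it would satisfy $\bar\gamma(u)=\bar\gamma(\pm u+u_0)$ identically. The minus sign gives a point with zero velocity, and the plus sign gives a period at most $\tau_0$. So we may assume that no $\bar\gamma(t_i)$ is one of these double points.

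\medskip\noindent\textbf{Choice of the fields.}\quad The covector $p(t)$ vanishes on $\bar e(t)$ and is at least $1/2$ on $\bar\gamma'(t)$. In normal coordinates $x$ at $\bar\gamma(t_l)$ there is therefore a linear function $\ell$ of bounded norm with $\ell(\bar e(t_l))=1$ and $\ell(\bar\gamma'(t_l))=0$. Also $\tilde q(t)$ is horizontal, and its length is at least $1$ and bounded. Choose a constant vector $E$ with $|E|\le1$ and $\langle\tilde q(t_l),E\rangle=1$. Let $Y_l$ be the horizontal lift of
$$c_l\,\rho^{-1}\chi(x/\rho)\,\ell(x)\,E,$$
where $\chi\ge0$ is a fixed bump function and $\rho$ is small. We choose the bounded constant $c_l$ so that the integral of $\sigma$ over the passage near $t_l$ tends to $1$ as $\rho\to0$.

For small $\rho$ there is no other passage through the support during $|t|\le\tau_0/2$. Moreover $|\sigma|\le C/\rho$. The curve $\bar\gamma$ has speed at least $1/2$ and bounded acceleration, so it spends time at most $C\rho$ in the support during any unit interval. Since $\vartheta$ decays rapidly, the times $|t|>\tau_0/2$ contribute less than $1/(4d)$ to (\ref{func}), provided $\tau_0$ is large enough. This fixes $\tau_0$. The matrix of the functionals (\ref{func}) on $Y_1,\dots,Y_d$ is then diagonally dominant, which proves the claim.

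\medskip\noindent\textbf{Transversality.}\quad Invariant polynomial fields are $C^1$-dense among invariant smooth fields, so the claim also holds for polynomial fields. Formula (\ref{signal}) with $y=r$ makes sense for all pairs near $(\xi,q)$, flat or not. The functionals (\ref{func}) depend smoothly on these pairs, which form a manifold of dimension less than $d$.

The set of points of $\mathcal{X}$ where $Y_0$ is not active is compact, and the claim applies to each of them. Cover this set by finitely many neighborhoods, on each of which the corresponding functionals are independent on one finite dimensional space $\mathcal{Y}\ni Y_0$ of invariant polynomial fields. Over each neighborhood, the common zeros of the functionals form a submanifold of codimension $d$ in the product with $\mathcal{Y}$. Its projection to $\mathcal{Y}$ has measure zero. So almost every $Y\in\mathcal{Y}$ is active at all points of $\mathcal{X}$ in these neighborhoods. If $Y$ is close to $Y_0$, it is active on the rest of $\mathcal{X}$ as well.
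\end{proof}

It remains to choose $W$, determine the short closed geodesics, and write down $Y_0$. Since $\tau_0$ does not depend on $W$, we may take $W$ as small as we like compared with $1/\tau_0$. This also gives the bi-Lipschitz statement of the introduction.

\section{Proof of Theorem \ref{main3}}

Here $U$ is trivial. Let $W$ rotate the complex coordinates $z_{j,a}$ of $S_j$ with distinct positive speeds $w_{j,a}$. We take them so small that $|W|\le1/2$, $\tau_0w_{j,a}<1$ and $2w_{j,a}<n^{-1/2}$. If $S_j$ is even dimensional, let $h_j$ be its real coordinate. If it is odd dimensional, put $h_j=\sum_a\re z_{j,a}$.

\medskip\noindent\textbf{The short closed geodesics.}\quad Consider a closed geodesic of length $\tau\le\tau_0$. On each factor, $\exp(\tau W)$ rotates the coordinate planes by distinct angles in $(0,1)$. There are two cases for a factor $S_j$.
\begin{description}
\item{\rm (1)} $r_j=0$. Then $x_j$ is fixed by $\exp(\tau W)$. So $S_j$ is even dimensional and $x_j$ is a pole $h_j=\pm1$. We call this factor \emph{static}.
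\item{\rm (2)} $r_j>0$. Then the plane of the great circle is invariant under $\exp(\tau W)$, so it is a coordinate plane, say the $a$-th. If $\epsilon_j=\pm1$ is the direction of motion, then $\tau(r_j+\epsilon_jw_{j,a})\in2\pi\mathbb{Z}$. We call this factor \emph{moving}.
\end{description}
The integers in (2) are bounded and not all zero. Given these integers, the planes and the signs, the equation $\sum r_j^2=1$ leaves at most two values of $\tau$. Hence only finitely many vectors $(\epsilon_jr_j)$ occur.

\medskip\noindent\textbf{The field $Y_0$.}\quad Let $R_i$ be the Killing field of $S_i$ which rotates all complex coordinates with speed $1$. For $S_i$ even dimensional, let $E_i$ be the tangential part of the constant vector $(1,\dots,1,0)$. For real constants $c_{ji}$ put
$$Y_0=\sum_jh_j\Big(\sum_ic_{ji}R_i+\sum_{\dim S_i\ \mathrm{even}}h_iE_i\Big).$$

Let $(\xi,q)\in\mathcal{X}$ lie on a short closed geodesic. For moving $i$ write $q_i=u_ip_i$. For a moving $j$, choose $e$ as follows. If $S_j$ is even dimensional, $e$ is the direction of the real axis, and $dh_j(e(t))=1$. If it is odd dimensional, $e$ is the real unit vector of a coordinate plane $a'$ other than the plane of motion, and $dh_j(e(t))=\cos w_{j,a'}t$.

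Recall that $\tilde q$ has no component in $S_j$. Also $R_i$ vanishes on the static factors, and $h_i$ vanishes on the even dimensional moving ones. Hence
$$\sigma(t)=dh_j(e(t))\Big(\sum_{i\ \mathrm{moving}}c_{ji}\epsilon_ir_i(u_i-u_j)+\sum_{i\ \mathrm{static}}h_i\sum_a\re\big(q_{i,a}e^{\sqrt{-1}\,w_{i,a}t}\big)\Big).$$

Suppose that $Y_0$ is not active at $(\xi,q)$. First take $j$ with $r_j\ge n^{-1/2}$. All frequencies of $\sigma$ lie in $(-r_j,r_j)$, so $\sigma\equiv0$. As the $w_{i,a}$ are distinct and positive, $q_i=0$ for all static $i$.

Next let $i_0$ be the odd dimensional factor if there is one, and any moving factor otherwise. For each moving $j\ne i_0$ the function $\sigma$ is now constant, so it vanishes:
$$\sum_{i\ \mathrm{moving}}c_{ji}\epsilon_ir_i(u_i-u_j)=0 .$$
This is a square linear system for the differences $u_j-u_{i_0}$. Its determinant is a polynomial in the $c_{ji}$, which is nonzero at $c_{ji}=\delta_{ii_0}$. Only finitely many such systems occur, so we can choose the $c_{ji}$ once and for all so that every one of them is nonsingular. Then all $u_j$ are equal and $q$ is a multiple of $p$, which is a contradiction.

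Thus $Y_0$ satisfies the hypothesis of Proposition \ref{short}, and Theorem \ref{criterion} completes the proof of Theorem \ref{main3}.

\section{Proof of Theorems \ref{main1} and \ref{main2}}

Let $N=S^{2m+1}\times S^2$, and let $U$ be the circle which defines $M_{m,k}$. Let $W$ rotate $z_0,\dots,z_m$ with distinct positive speeds $w_0,\dots,w_m$, and rotate $\zeta$ with speed $w$. We assume
$$k\max_aw_a<w<\min\{1/4,\,1/\tau_0\}.$$
Put $\mu_1=\langle p_1,iz\rangle$ and $\mu_2=\langle p_2,i\zeta\rangle$. The covector $\xi$ is horizontal if and only if $\mu_1+k\mu_2=0$.

\begin{lemma}\label{closed}
Let $(\xi,q)\in\mathcal{X}$ lie on a closed geodesic of length $\tau\le\tau_0$. Then $p_2=0$, the point $x_2$ is a pole, and $q\in T_{x_2}S^2=\mathbb{C}$. Moreover there are indices $a\ne a'$ such that the great circle in $S^{2m+1}$ is
$$(z_a,z_{a'})=(\alpha e^{it},\alpha'e^{-it}),\qquad|\alpha|=|\alpha'|=1/\sqrt2 .$$
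\end{lemma}

\begin{proof}
We first show that $\mu_1=\mu_2=0$. If $r_1=0$ or $r_2=0$, this follows from $\mu_1+k\mu_2=0$. Otherwise $q=(u_1p_1,u_2p_2)$ with $u_1\neq u_2$, and horizontality of $q$ gives the second equation $u_1\mu_1+ku_2\mu_2=0$. In particular, if $r_2>0$, the great circle in $S^2$ is a meridian.

Since the geodesic closes up in $M_{m,k}$, there is $\lambda\in U$ such that $\varrho=\lambda^{-1}\exp(\tau W)$ carries the position and velocity of the great circles at time $\tau$ to those at time $0$. The eigenvalues $\lambda^{-1}e^{i\tau w_a}$ of $\varrho$ on $\mathbb{C}^{m+1}$ are distinct.

Suppose that $r_1=0$. Then $z$ is fixed by $\varrho$, so $\lambda=e^{i\tau w_a}$ for some $a$. Hence $\varrho$ rotates $S^2$ by the angle $\tau(w-kw_a)\in(0,1)$. This rotation preserves no meridian, which contradicts $r_2>0$.

So $r_1>0$, and $\varrho$ acts as a rotation on the plane of the great circle in $S^{2m+1}$. This plane is not a complex line, because $\mu_1=0$. Therefore it lies in the sum of two coordinate lines $a,a'$ with conjugate non-real eigenvalues, and it is invariant under $\mathrm{diag}(i,-i)$. After interchanging $a$ and $a'$ if necessary, the great circle is $(\alpha e^{ir_1t},\alpha'e^{-ir_1t})$. The condition $\mu_1=0$ gives $|\alpha|=|\alpha'|$.

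Since the two eigenvalues are conjugate, $\lambda^2=e^{i\tau(w_a+w_{a'})}$. So $\varrho$ multiplies $\zeta$ by
$$\pm e^{i\tau(w-k(w_a+w_{a'})/2)},$$
which is not real. Again no meridian is preserved. Hence $r_2=0$, $r_1=1$, and $x_2$ is a pole. Finally $q_1$ is a multiple of $p_1$ and $q\perp p$, so $q_1=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $Y_0$ be the field which is tangent to the factor $S^2$ and equals the tangential part of
$$\big((z_0+\cdots+z_m)^k,\,0\big)\in\mathbb{C}\times\mathbb{R}.$$
It is polynomial and $U$-invariant. On a geodesic as in Lemma \ref{closed}, take $j=1$ and $e=(\alpha,-\alpha')/|(\alpha,-\alpha')|=(\alpha,-\alpha')$. This is a constant unit normal of the great circle. Then $\tilde q=q$, and $\sigma$ is the real part of
$$k\,\bar q\,e^{-iwt}\Big(\alpha e^{i(1+w_a)t}+\alpha'e^{i(-1+w_{a'})t}\Big)^{k-1}\Big(\alpha e^{iw_at}-\alpha'e^{iw_{a'}t}\Big).$$
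Expanding, we get nonzero terms with the frequencies
$$(2l-k+1)+\big(l'w_a+(k-l')w_{a'}-w\big),\qquad0\le l\le k-1,\quad l'\in\{l,l+1\}.$$
The second bracket lies in $(-\frac14,0)$. So these frequencies are distinct and no two of them add up to zero. Hence all of them occur in $\sigma$. For one value of $l$ the integer $2l-k+1$ equals $0$ or $1$, and the corresponding frequencies lie in $(-1,1)$. Thus $Y_0$ is active at $(\xi,q)$. Proposition \ref{short} and Theorem \ref{criterion} now give the metric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The manifold $M_{m,k}$ is simply connected and has dimension $2m+2$. By the Leray--Hirsch theorem,
$$H^*(M_{m,k};\mathbb{Z})=\mathbb{Z}[u,v]/(u^{m+1},\,v^2+kuv),\qquad\deg u=\deg v=2 .$$
For $m\ge2$ the kernel of the cup product $\mathrm{Sym}^2H^2\to H^4$ is generated by the binary quadratic form $v^2+kuv$. Its discriminant $k^2$ is therefore a homotopy invariant. So for fixed $m\ge2$ the manifolds $M_{m,k}$, $k\ge1$, have pairwise distinct homotopy types. Each of them has a Finsler metric of positive flag curvature by Theorem \ref{main2}.
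\end{proof}

\begin{thebibliography}{99}
\bibitem{AZ} A. Agrachev and I. Zelenko, Geometry of Jacobi curves I, J. Dynam. Control Systems 8 (2002), 93--140.
\bibitem{AW} S. Aloff and N. Wallach, An infinite family of distinct 7-manifolds admitting positively curved Riemannian structures, Bull. Amer. Math. Soc. 81 (1975), 93--97.
\bibitem{AD1} J. C. \'Alvarez Paiva and C. E. Dur\'an, Isometric submersions of Finsler manifolds, Proc. Amer. Math. Soc. 129 (2001), 2409--2417.
\bibitem{AD2} J. C. \'Alvarez Paiva and C. E. Dur\'an, Geometric invariants of fanning curves, Adv. in Appl. Math. 42 (2009), 290--312.
\bibitem{Ber} M. Berger, Les vari\'et\'es riemanniennes homog\`enes normales simplement connexes \`a courbure strictement positive, Ann. Scuola Norm. Sup. Pisa 15 (1961), 179--246.
\bibitem{DX} S. Deng and M. Xu, Recent progress on homogeneous Finsler spaces with positive curvature, arXiv:1612.08372.
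\bibitem{GT} F. Gesztesy and E. Tsekanovskii, On matrix-valued Herglotz functions, Math. Nachr. 218 (2000), 61--138.
\bibitem{Kat} A. B. Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973), 539--576.
\bibitem{Lem} L. Lempert, La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule, Bull. Soc. Math. France 109 (1981), 427--474.
\bibitem{LS} L. Lempert and R. Sz\H{o}ke, Global solutions of the homogeneous complex Monge--Amp\`ere equation and complex structures on the tangent bundle of Riemannian manifolds, Math. Ann. 290 (1991), 689--712.
\bibitem{Wal} N. Wallach, Compact homogeneous Riemannian manifolds with strictly positive curvature, Ann. of Math. 96 (1972), 277--295.
\bibitem{XD} M. Xu and S. Deng, Normal homogeneous Finsler spaces, Transform. Groups 22 (2017), 1143--1183.
\bibitem{XDHH} M. Xu, S. Deng, L. Huang and Z. Hu, Even dimensional homogeneous Finsler spaces with positive flag curvature, arXiv:1407.3582.
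\bibitem{XZ} M. Xu and W. Ziller, Reversible homogeneous Finsler metrics with positive flag curvature, arXiv:1606.02474.
\bibitem{Zi} W. Ziller, Examples of Riemannian manifolds with non-negative sectional curvature, Surveys in Differential Geometry XI, International Press, 2007, 63--102.
\end{thebibliography}
\end{document}
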